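\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cneg}{c_{\mathrm{neg}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{{\bf On the cost of gluing scales into a metric of negative type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a doubling metric space need not be bi-Lipschitz equivalent to a metric of negative type. There are $n$-point spaces of bounded doubling constant for which every such embedding has distortion $\Omega(\sqrt{\log n/\log\log n})$. If the doubling constant $\lambda$ is at least $\log n$, the bound becomes $\Omega(\sqrt{\log\lambda\log n})$, which is tight. In this range, measured descent and the scale-gluing lemma cannot be improved even when Hilbert space is replaced by the whole feasible region of the Goemans--Linial semidefinite program.

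The same construction gives $n$-point metrics whose square roots embed in Hilbert space with bounded distortion, but which need distortion $\Omega(\sqrt{\log n})$ to embed in a metric of negative type. This is also tight. It determines the gap between the weak and the strong triangle inequalities for Sparsest Cut, which Lee and Moharrami had shown to be unbounded.
\end{abstract}

\section{Introduction}

A metric space can be nearly Euclidean at each distance scale and far from Euclidean as a whole. Does it become cheaper to assemble the scales if we ask for less than a Euclidean metric? For Sparsest Cut, the natural weaker targets are $L_1$ and, beyond it, the metrics of {\em negative type}: those of the form $\|f(x)-f(y)\|^2$ with $f$ a map into Hilbert space. These are the feasible solutions of the Goemans--Linial semidefinite program \cite{ARV,ALN,CNR}. We show that even this larger class offers essentially no savings.

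\medskip

Say that the scales of an $n$-point space $(X,d)$ have distortion $\alpha$ if, for each $\rho>0$, some $1$-Lipschitz map into Hilbert space sends all pairs at distance at least $\rho$ to pairs at distance at least $\rho/\alpha$. Lee's gluing lemma \cite{Lee05} then embeds $X$ in Hilbert space with distortion $O(\sqrt{\alpha\log n})$. A space with doubling constant $\lambda$ has $\alpha=O(\log\lambda)$ \cite{GKL}, and the resulting bound $O(\sqrt{\log\lambda\log n})$ was first obtained by measured descent \cite{KLMN}. Jaffe, Lee and Moharrami \cite{JLM} proved that both bounds are optimal for Euclidean targets, and gave tight bounds for $L_p$ with $p>1$. Their argument uses uniform convexity. For $L_1$ and bounded $\lambda$, arguments based on cuts gave the lower bound $\Omega(\sqrt{\log n/\log\log n})$ of Lee and Sidiropoulos \cite{LS} and the sharp bound $\Omega(\sqrt{\log n})$ of Naor and Young \cite{NY}, following \cite{CK,CKN}.

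Metrics of negative type have neither uniform convexity nor a decomposition into cuts, and there was reason to expect that gluing into them is free. By Assouad's theorem \cite{Assouad}, every doubling space has a map with $\|f(x)-f(y)\|^2\approx d(x,y)$, where the constants depend only on $\lambda$. All that is missing is the exact triangle inequality for the squared distances. For the Heisenberg group, which underlies \cite{CK,CKN,NY}, Lee and Naor \cite{LN} showed that it can be arranged. To our knowledge, it was open whether it can be arranged for every doubling space.

Call a space that has such a map $f$, doubling or not, a {\em half-snowflake}. Lee and Moharrami \cite{LM} proved that half-snowflakes need not be equivalent to metrics of negative type. Their examples are built from hypercubes of growing dimension, and their lower bound is a power of $\log n$ with exponent at most $1/3$. The best upper bound is $O(\sqrt{\log n})$, due to Chang, Naor and Ren \cite{CNR}.

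We answer the question for doubling spaces in the negative, with a bound that matches measured descent whenever $\lambda\ge\log n$. We also show that $\sqrt{\log n}$ is the correct order for half-snowflakes. For $\lambda<\log n$, a factor of $O(\sqrt{\log\log n/\log\lambda})$ remains between our lower bound and the upper bound, and we do not know which is correct.

\medskip
\noindent
{\bf Construction and analysis.}
We start from a two-dimensional torus and a graph $G$, viewed as a geodesic space. The space lies in the $\ell_\infty$ product of the torus with $k$ copies of $G$ of rapidly decreasing size. It is a union of {\em sheets}: isometric copies of the torus along which each fiber coordinate walks through $G$ as one of the two torus coordinates advances. The walks are synchronized with a fine mesh. As a result, only five fibers are visible at any given place and scale, and this controls the doubling constant (Section \ref{sec:construction}).

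Given a metric of negative type on this space, we record the largest average slope of a sheet at each of $k+1$ scales. There is a level at which this number grows by only $O(1/k)$. At that level, straight lines in the torus remain almost geodesic however they are tilted into the fiber. In Section \ref{sec:LB} we show that the fiber is then almost collapsed. To do so, we average the Hilbert space vectors over squares of side $\rho$ and compare different values of $\rho$. Passing to a fiber segment $N$ times longer costs a factor $N^2$, and averaging over a square $N$ times wider recovers a factor of order $N^2$. So the averaged squared length grows by only a constant factor while the segment grows by a factor $N$. This is the step that needs a two-dimensional base. The averaged map has a small Lipschitz constant, and an ordinary Euclidean Poincar\'e inequality for $G$ finishes the proof. Expanders give the bound for doubling spaces, and hypercubes give the bound for half-snowflakes (Section \ref{sec:snow}).

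Several ingredients come from earlier work. Walking through an expander in order to accumulate stretch across scales is the idea of \cite{JLM}, and \cite{LM} does the same with hypercubes. Selecting an efficient scale is coarse differentiation, as in \cite{LR}. Lines in all directions of a plane were used against $L_1$ in \cite{CK,LS}. Keeping the branch sets of different levels apart follows Laakso \cite{Laakso}. The averaging argument was suggested by the classical fact that a norm of negative type embeds in $L_1$ \cite{BDK}, although we do not use that fact.

\subsection{Preliminaries}

We write $A\lesssim A'$ or $A=O(A')$ when $A\le CA'$ for a universal constant $C$, and $A\approx A'$ when the inequality holds in both directions. For $v\in\R^2$ we put $|v|=\max(|v_1|,|v_2|)$, and we use the same notation for the induced distance on a torus. Let $\Theta=\{\theta\in\R^2:|\theta|=1\}$, with normalized length measure. Then
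\begin{equation}\label{eq:polar}
\int_{\R^2}\phi(v)\,dv=\int_0^\infty 8t\int_\Theta\phi(t\theta)\,d\theta\,dt .
\end{equation}

\medskip
\noindent
{\bf Embeddings and distortion.}
A (pseudo)metric $\psi$ has {\em negative type} if $\psi(x,y)=\|f(x)-f(y)\|^2$ for some map $f$ into a Hilbert space. Let $\cneg(X)$ be the infimum of the numbers $D$ for which some metric $\psi$ of negative type satisfies $d/D\le\psi\le d$. Every $L_1$ metric has negative type, so $\cneg(X)$ is at most the least distortion of $X$ in $L_p$, for every $p\in[1,2]$.

The space $X$ is a {\em $K$-half-snowflake} if some $f$ satisfies $d(x,y)/K\le\|f(x)-f(y)\|^2\le d(x,y)$ for all $x,y$. Here the squared distances need not form a metric. The {\em doubling constant} $\lambda(X)$ is the least $\lambda$ such that every ball is contained in a union of $\lambda$ balls of half its radius.

Our two main results are the following.

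\begin{theorem}\label{thm:doubling}
There is a constant $\lambda_0$ such that, for all $n\ge\lambda\ge\lambda_0$, some metric space $X$ with $|X|\le n$ and $\lambda(X)\le\lambda$ satisfies
$$\cneg(X)\gtrsim\log\lambda\,\sqrt{\frac{\log n}{\log\lambda+\log\log n}} .$$
In particular, $\cneg(X)\gtrsim\sqrt{\log\lambda\log n}$ when $\lambda\ge\log n$.
\end{theorem}

\begin{theorem}\label{thm:snow}
There is a constant $K$ such that, for all large $n$, some $K$-half-snowflake $X$ with $|X|\le n$ satisfies $\cneg(X)\gtrsim\sqrt{\log n}$.
\end{theorem}

The last assertion of Theorem \ref{thm:doubling} is tight by \cite{KLMN}. Theorem \ref{thm:snow} is tight by \cite{CNR}, which embeds every $n$-point $K$-half-snowflake in Hilbert space with distortion $O_K(\sqrt{\log n})$.

\section{Metric construction}\label{sec:construction}

\subsection{Ramps and sheets}

Fix an integer $k\ge1$ and a connected simple graph $G=(V,E)$ with $E\neq\emptyset$. Let $Y$ be the geodesic space obtained by making each edge a unit interval. Let $m$ be its diameter, so $1\le m\le|E|$. Take $B$ to be the least power of $16$ with $B\ge400k^3m$, and for $0\le j\le k$ put
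$$a_j=B^{-3j},\qquad r_j=a_j/B,\qquad w_j=a_j/B^2 .$$
For $1\le j\le k$, let $Y_j$ be $Y$ with all distances multiplied by $a_j$. Divide every edge of $Y_j$ into {\em mesh edges} of length $w_j$, and call their endpoints {\em mesh points}. Let $\T=(\R/\Z)^2$, and give
$$Z=\T\times Y_1\times\cdots\times Y_k$$
the maximum metric $d$. Finally, fix the offset $o=(1/8,1/4)$.

\begin{definition}
A {\em walk} at level $j$ is a continuous map $\gamma:\R/\Z\to Y_j$ that traverses one mesh edge at unit speed during each interval $[pw_j,(p+1)w_j]$, $p\in\Z$. A {\em ramp} at level $j$ is a map $\tau:\T\to Y_j$ of the form
$$\tau(v)=\gamma(v_i-o_iw_j),$$
where $\gamma$ is a walk and $i\in\{1,2\}$. A {\em sheet} is a map $\sigma:\T\to Z$ of the form $\sigma(v)=(v,\tau_1(v),\dots,\tau_k(v))$, where $\tau_j$ is a ramp at level $j$.
\end{definition}

There are finitely many sheets. Let $\cX\subseteq Z$ be the union of their images. Our space $X=X(G,k)$ consists of the points of $\cX$ whose torus coordinate lies in $(w_k\Z/\Z)^2$.

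\begin{observation}\label{obs:basic}
\mbox{}
\begin{enumerate}
\item[(a)] Ramps and sheets are $1$-Lipschitz. Hence every point of $\cX$ is within $w_k$ of $X$.
\item[(b)] For every $y\in Y_j$, some ramp at level $j$ stays within $w_j$ of $y$.
\item[(c)] $\log|X|\lesssim k\log(2k|E|)$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) is immediate. For (b), walk back and forth on a mesh edge containing $y$; this is a closed walk because $1/w_j$ is even. For (c), note that the distance from $\gamma(t)$ to the nearest mesh point equals the distance from $t$ to $w_j\Z$. So at a given $v$, the ramps of level $j$ take at most four values on each mesh edge. Thus $|X|\le w_k^{-2}(4|E|B^2)^k$.
\end{proof}

\subsection{The doubling constant}

\begin{claim}\label{claim:doubling}
$\lambda(X(G,k))\le64\,(24|E|)^5$ for every $k$.
\end{claim}

The claim follows from two lemmas. The first says that ramps can branch only near certain lines in $\T$. The second says that few levels have such a line near any one point.

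Write $\|s\|_j$ for the distance from $s$ to $w_j\Z$. Let $\mathcal L$ consist of the four linear forms $2v_1$, $2v_2$, $v_1+v_2$ and $v_1-v_2$, and set
$$\beta_j(v)=\min_{L\in\mathcal L}\|L(v-w_jo)\|_j .$$
This is a $2$-Lipschitz function on $\T$.

\begin{lemma}\label{lem:branch}
Let $(v,y_1,\dots,y_k)$ and $(v',y_1',\dots,y_k')$ be points of $\cX$. If $|v-v'|<d(y_j,y_j')\le w_j/2$, then
$$\beta_j(v)\le d(y_j,y_j')+|v-v'| .$$
\end{lemma}

\begin{proof}
Put $t=v-w_jo$ and $t'=v'-w_jo$. Parametrize a shortest path from $y_j$ to $y_j'$ by arc length on an interval $[p,p']$, shifted so that the point with parameter $s$ is at distance $\|s\|_j$ from the mesh points. Since $y_j$ and $y_j'$ are values of ramps, there are signs $\varepsilon,\varepsilon'$ and indices $i,i'$ with
$$p\equiv\varepsilon t_i,\qquad p'\equiv\varepsilon't'_{i'}\pmod{w_j}.$$
If $(\varepsilon,i)=(\varepsilon',i')$, then $d(y_j,y_j')=\|p'-p\|_j\le|v-v'|$, contrary to the hypothesis. Otherwise $\varepsilon t_i-\varepsilon't_{i'}=\pm L(t)$ for some $L\in\mathcal L$, and $\|L(t)\|_j\le(p'-p)+|v-v'|$.
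\end{proof}

\begin{lemma}\label{lem:sparse}
For every $v\in\T$ and $s>0$, at most four levels $j$ satisfy $\beta_j(v)\le s<w_j/16$.
\end{lemma}

\begin{proof}
Otherwise two such levels $j'<j$ attain their minimum at the same form $L$. Then $L(v)$ is within $s$ of each of the sets $w_{j'}(\Z+L(o))$ and $w_j(\Z+L(o))$. The first set is contained in $w_j\Z$, because $8$ divides $w_{j'}/w_j$. The second is at distance at least $w_j/8$ from $w_j\Z$, because $L(o)\in\{1/4,\,1/2,\,3/8,\,-1/8\}$. This gives $w_j\le16s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:doubling}]
Let $U$ be a ball of radius $\rho$ in $X$ whose center has torus coordinate $v$. Call a level $j$ {\em active} if $w_j>96\rho$ and $\beta_j(v)\le6\rho$, or if $j$ is the first level with $w_j\le96\rho$. By Lemma \ref{lem:sparse}, at most five levels are active.

A ball of radius $\rho$ in $Y_j$ meets each of the $|E|$ edges in at most three intervals of length at most $2\rho$. It is therefore covered by $24|E|$ sets of diameter at most $\rho/4$. A ball of radius $\rho$ in $\T$ is covered by $64$ such sets. So we can split $U$ into at most $64(24|E|)^5$ parts, on each of which the torus coordinate and the active coordinates vary by at most $\rho/4$. It remains to check that the inactive coordinates also vary by at most $\rho/4$ on each part.

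Let $j$ be inactive. If $w_j\le96\rho$, then also $w_{j-1}\le96\rho$, and $Y_j$ has diameter $ma_j=mw_{j-1}/B<\rho/4$. If $w_j>96\rho$, then $\beta_j(v)>6\rho$, so $\beta_j>4\rho$ at the torus coordinate of every point of $U$. Any two points of $U$ are within $2\rho$ of each other. By Lemma \ref{lem:branch}, their $Y_j$ coordinates are then no farther apart than their torus coordinates.
\end{proof}

\section{Lower bound}\label{sec:LB}

Fix a metric $\psi$ of negative type on $X=X(G,k)$ with $d/D\le\psi\le d$. Extend $\psi$ to $Z$ by composing with a nearest-point map $Z\to X$, breaking ties by a fixed order. The extension is a measurable pseudometric $\psi(z,z')=\|f(z)-f(z')\|^2$, where $f$ takes finitely many values in a Hilbert space $H$. With $\eta=d(z,X)+d(z',X)$, it satisfies
\begin{equation}\label{eq:extend}
\frac{d(z,z')-\eta}{D}\le\psi(z,z')\le d(z,z')+\eta .
\end{equation}

For a measurable map $\sigma:\T\to Z$ and $v\in\R^2$, let
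$$g_\sigma(v)=\E_{u\in\T}\,\psi(\sigma(u),\sigma(u+v)).$$
This is an even function of $v$. The {\em slope} of $\sigma$ at scale $r$ is
$$S(\sigma,r)=\frac1r\int_\Theta g_\sigma(r\theta)\,d\theta .$$
For $0\le j\le k$, let $S_j$ be the maximum of $S(\sigma,r_j)$ over all sheets. By \eqref{eq:extend} we have $0\le S_j\le1+2w_k/r_j\le2$. Hence we can fix a level $j\ge1$ and a sheet $\sigma$ with
\begin{equation}\label{eq:efficient}
S(\sigma,r_{j-1})=S_{j-1}\ge S_j-2/k .
\end{equation}

From now on we multiply $d$ and $\psi$ by $1/a_j$, which leaves slopes unchanged. Then $Y_j=Y$, the torus has side $B^{3j}$, and the scales $r_{j-1},r_j,w_j$ become
$$R=B^2,\qquad r=B^{-1},\qquad w=B^{-2}.$$
For $v\in\T$ and $y\in Y$, let $[v,y]$ be the point $\sigma(v)$ with its $Y_j$ coordinate replaced by $y$. By Observation \ref{obs:basic}, this point is within $2w$ of $X$, and
$$d([v,y],[v',y'])=\max(|v-v'|,d(y,y')).$$

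We symmetrize over the translations of the torus and the reflection $v\mapsto-v$. For $v\in\R^2$ and $y\in Y$, let $\bar f(v,y)\in L_2(\T\times\{\pm1\};H)$ be the function $(u,\varepsilon)\mapsto f([u+\varepsilon v,y])$, where $u$ and $\varepsilon$ are uniformly distributed. Put
$$g(y,y';v)=\E_{u,\varepsilon}\,\psi([u,y],[u+\varepsilon v,y']).$$
The following facts come from the definitions, the triangle inequality for $\psi$, and \eqref{eq:extend}.
\begin{enumerate}
\item[(F1)] $\|\bar f(v,y)-\bar f(v',y')\|^2=g(y,y';v'-v)$. Moreover, $g$ is symmetric in $y,y'$ and even in $v$.
\item[(F2)] $g(y,y'';v+v')\le g(y,y';v)+g(y',y'';v')$.
\item[(F3)] $g(y,y';v)\le\max(|v|,d(y,y'))+4w$, and $g(y,y';0)\ge(d(y,y')-4w)/D$.
\end{enumerate}

We compare $g$ with the coarse slope of $\sigma$. For $\theta\in\Theta$ and $0\le t\le2$, define
$$s(\theta)=\frac{g_\sigma(R\theta)}{R}-\frac1k,\qquad e(y,y';t\theta)=g(y,y';t\theta)-t\,s(\theta).$$
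We call $e$ the {\em excess}. It satisfies (F2) whenever $v$ and $v'$ are nonnegative multiples of the same $\theta$ and $|v+v'|\le2$. By \eqref{eq:efficient},
\begin{equation}\label{eq:s}
\int_\Theta s(\theta)\,d\theta\ge S_j-3/k .
\end{equation}

\begin{lemma}\label{lem:positive}
$e(y,y';v)\ge0$ for all $y,y'\in Y$ and $|v|\le2$.
\end{lemma}

\begin{proof}
The case $v=0$ is clear, so let $v=t\theta$ with $0<t\le2$, and put $M=\lfloor R/t\rfloor$. Apply (F2) along $M$ steps of displacement $t\theta$ that alternate between $y$ and $y'$. This gives
$$g(y,y^*;Mt\theta)\le M\,g(y,y';t\theta)$$
for some $y^*\in\{y,y'\}$. The point $\sigma(u)$ is within $m$ of $[u,y]$, and $\sigma(u+\varepsilon R\theta)$ is within $2m$ of $[u+\varepsilon Mt\theta,y^*]$. The triangle inequality and \eqref{eq:extend} now give
$$g_\sigma(R\theta)\le\frac Rt\,g(y,y';t\theta)+4m .$$
Divide by $R$ and use $4m/R\le1/k$.
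\end{proof}

Let $\Lambda=\{r,16r,16^2r,\dots,1\}$. For $\ell\in\Lambda$, cut each edge of $Y$ into pieces of length $\ell$, and call these the {\em $\ell$-segments}. The next lemma says that the excess is small as soon as the displacement in the torus is at least the displacement in the fiber.

\begin{lemma}\label{lem:small}
We have
$$\int_\Theta e(y,y';t\theta)\,d\theta\lesssim\frac tk+r$$
in each of the following cases.
\begin{enumerate}
\item[(a)] $y=y'$ and $0\le t\le2$.
\item[(b)] $y,y'$ are the endpoints of an $\ell$-segment and $\ell\le t\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), let $\gamma:\R\to Y$ be constantly $y$. In case (b), let $\gamma$ run back and forth along the segment at unit speed, with $\gamma(0)=y$ and $\gamma(\ell)=y'$. In both cases $\gamma$ is even, and it has a period that divides the side of the torus. In case (b) we use the period $2\ell$.

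Fix $i\in\{1,2\}$ and put $\sigma_c(v)=[v,\gamma(v_i+c)]$ for $c\in\R$. Each $\sigma_c$ stays within $w$ of a sheet. In case (a) this is Observation \ref{obs:basic}(b). In case (b) it follows by rounding $c$ to $w(\Z-o_i)$. By \eqref{eq:extend} and the triangle inequality,
$$S(\sigma_c,r)\le S_j+10w/r\le S_j+1/k .$$
Let $c$ be uniform over a period. Substituting $c-u_i$ for $c$ gives
$$\E_c\,g_{\sigma_c}(r\theta)=\E_{c,u}\,\psi\big([u,\gamma(c)],[u+r\theta,\gamma(c+r\theta_i)]\big).$$
The left side is even in $\theta$. Replace $(\theta,c)$ by $(-\theta,-c)$ and use that $\gamma$ is even. We find that the identity also holds with $u-r\theta$ in place of $u+r\theta$. So both sides equal $\E_c\,g(\gamma(c),\gamma(c+r\theta_i);r\theta)$. Together with \eqref{eq:s}, this yields
\begin{equation}\label{eq:child}
\int_\Theta z_i(\theta)\,d\theta\le\frac{4r}k,\qquad\text{where}\quad z_i(\theta)=\E_c\,e(\gamma(c),\gamma(c+r\theta_i);r\theta).
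\end{equation}
By Lemma \ref{lem:positive}, $z_i\ge0$.

In case (a), (F2) and (F3) give $g(y,y;t\theta)\le(t/r)\,g(y,y;r\theta)+2r$. Hence $e(y,y;t\theta)\le(t/r)z_1(\theta)+2r$, and we conclude by \eqref{eq:child}.

In case (b), given $\theta$, choose $i$ with $|\theta_i|=1$. For every $c$,
$$e(\gamma(c),\gamma(c+\ell\theta_i);\ell\theta)\le\sum_{p=0}^{\ell/r-1}e\big(\gamma(c+pr\theta_i),\gamma(c+(p+1)r\theta_i);r\theta\big).$$
Average this over $c\in[0,r)\cup[\ell,\ell+r)$. When $p$ is also uniform, $c+pr\theta_i$ is uniform modulo $2\ell$, so the right side averages to $(\ell/r)z_i(\theta)$. On the left, the points $\gamma(c)$ and $\gamma(c+\ell\theta_i)$ are within $r$ of $y$ and $y'$, in some order. By (F1)--(F3),
$$e(y,y';\ell\theta)\le\frac\ell r\big(z_1(\theta)+z_2(\theta)\big)+O(r).$$
Integrating over $\Theta$ proves (b) for $t=\ell$. For larger $t$, use (a) and the inequality
$$e(y,y';t\theta)\le e(y,y';\ell\theta)+e(y',y';(t-\ell)\theta).\qedhere$$
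\end{proof}

Up to this point we have used only the triangle inequality. We now use the Hilbert space structure. For $0<\rho\le2$, let $F_\rho(y)$ be the average of $\bar f(v,y)$ over $v\in[0,\rho]^2$, and write
$$Q_\rho(y,y')=\|F_\rho(y)-F_\rho(y')\|^2 .$$

\begin{lemma}\label{lem:average}
If $\ell\in\Lambda$ and $y,y'$ are the endpoints of an $\ell$-segment, then
$$Q_{2\ell}(y,y')\lesssim\frac\ell k+\sqrt{r\ell}.$$
\end{lemma}

\begin{proof}
The difference of two independent uniform points of $[0,\rho]^2$ has density
$$\varphi_\rho(v)=\rho^{-2}(1-|v_1|/\rho)_+(1-|v_2|/\rho)_+ .$$
Independent random vectors $U,W$, with independent copies $U',W'$, satisfy
$$\|\E U-\E W\|^2=\E\|U-W\|^2-\tfrac12\E\|U-U'\|^2-\tfrac12\E\|W-W'\|^2 .$$
By (F1), this gives
$$Q_\rho(y,y')=\int\Big(e(y,y';v)-\tfrac12e(y,y;v)-\tfrac12e(y',y';v)\Big)\varphi_\rho(v)\,dv ,$$
where we may write $e$ for $g$ because the terms involving $s$ cancel. By Lemma \ref{lem:positive}, Lemma \ref{lem:small}(a) and \eqref{eq:polar},
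\begin{equation}\label{eq:sandwich}
Q_\rho(y,y')\le\int e(y,y';v)\varphi_\rho(v)\,dv\le Q_\rho(y,y')+O(\rho/k+r).
\end{equation}

Let $A(\ell)$ be the maximum of $Q_{2\ell}(y,y')$ over the $\ell$-segments. Suppose $16\ell\le1$, and consider an $\ell$-segment with endpoints $y,y'$. We have $\varphi_{32\ell}\le(32\ell)^{-2}$ everywhere, and $\varphi_{2\ell}(v)\ge(4\ell)^{-2}$ for $|v|\le\ell$. So $\varphi_{32\ell}\le\varphi_{2\ell}/64$ on $\{|v|\le\ell\}$. On $\{\ell\le|v|\le32\ell\}$ we can apply Lemma \ref{lem:small}(b). Since $e\ge0$, two applications of \eqref{eq:sandwich} give
\begin{align*}
Q_{32\ell}(y,y')&\le\frac1{64}\int e(y,y';v)\varphi_{2\ell}(v)\,dv+O(\ell/k+r)\\
&\le\frac1{64}A(\ell)+O(\ell/k+r).
\end{align*}
A $16\ell$-segment consists of sixteen $\ell$-segments. The triangle inequality in Hilbert space therefore costs a factor $16^2$, and
$$A(16\ell)\le4A(\ell)+O(\ell/k+r).$$
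To start the recursion, Jensen's inequality gives $Q_\rho(y,y')\le g(y,y';0)$, so $A(r)\le2r$ by (F3). For $\ell=16^pr$ we obtain
$$A(\ell)\lesssim\sum_{q=0}^p4^{p-q}\Big(\frac{16^qr}k+r\Big)\lesssim\frac\ell k+4^pr=\frac\ell k+\sqrt{r\ell}.\qedhere$$
\end{proof}

We can now convert a Euclidean Poincar\'e inequality for $G$ into a lower bound for negative type. Below, $\E_{y,y'\in V}$ is the average over two independent uniform vertices.

\begin{theorem}\label{thm:transfer}
Let $h=\E_{y,y'\in V}\,d(y,y')$, where $d$ is the path metric of $G$. Suppose that $P\ge1$ and that every map $F$ from $V$ into a Hilbert space satisfies
\begin{equation}\label{eq:poincare}
\E_{y,y'\in V}\|F(y)-F(y')\|^2\le P\max_{yy'\in E}\|F(y)-F(y')\|^2 .
\end{equation}
Then
$$\cneg(X(G,k))\gtrsim h\,\min\big(\sqrt{k/P},\,k/P\big).$$
\end{theorem}

\begin{proof}
Let $\ell$ be the least element of $\Lambda$ with $\ell\ge\min(1,\sqrt{P/k})$. Since $r\le k^{-3}$ and $\ell\ge k^{-1/2}$, we have $\ell\approx\min(1,\sqrt{P/k})$ and $\sqrt{r\ell}\le\ell/k$. An edge of $G$ consists of $1/\ell$ segments. By Lemma \ref{lem:average}, its endpoints satisfy
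$$Q_{2\ell}(y,y')\lesssim\ell^{-2}\cdot\frac\ell k=\frac1{k\ell}.$$
Applying \eqref{eq:poincare} to $F_{2\ell}$ gives $\E_{y,y'\in V}Q_{2\ell}(y,y')\lesssim P/(k\ell)$.

By Jensen's inequality, (F1) and (F3), every $y$ satisfies $\|\bar f(0,y)-F_{2\ell}(y)\|^2\le2\ell+4w\lesssim\ell$. Therefore
$$\frac{h-4w}D\le\E_{y,y'\in V}\,g(y,y';0)\lesssim\frac P{k\ell}+\ell\lesssim\max\big(\sqrt{P/k},\,P/k\big).$$
Since $h\ge1/2$ and $4w\le1/4$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
Let $c>0$ be a small constant, and take $\lambda_0$ large in terms of $c$. Choose a $3$-regular expander $G$ with $\lambda^c/2\le|E|\le\lambda^c$. Then $h\gtrsim\log\lambda$, and \eqref{eq:poincare} holds with $P=O(1)$; see \cite{LLR,HLW}. Put
$$k=\max\Big(1,\Big\lfloor\frac{c\log n}{\log\lambda+\log\log n}\Big\rfloor\Big).$$
Claim \ref{claim:doubling} gives $\lambda(X)\le\lambda$, and Observation \ref{obs:basic}(c) gives $|X|\le n$. By Theorem \ref{thm:transfer}, $\cneg(X)\gtrsim\sqrt k\,\log\lambda$.
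\end{proof}

\begin{corollary}
For $\log\log n\le\alpha\le\log n$, there are spaces with at most $n$ points whose scales have distortion $O(\alpha)$ and which satisfy $\cneg\gtrsim\sqrt{\alpha\log n}$. There is also a compact doubling space that has no bi-Lipschitz embedding into a metric space of negative type.
\end{corollary}

\begin{proof}
For the first statement, apply Theorem \ref{thm:doubling} with $\log\lambda=\alpha$, and recall that the scales have distortion $O(\log\lambda)$ \cite{GKL}.

For the second, let $G$ be a single edge. The spaces $X_k=X(G,k)$ have diameter at most $1/2$, uniformly bounded doubling constants, and $\cneg(X_k)\gtrsim\sqrt k$. Take the disjoint union of the rescaled spaces $2^{-k}X_k$, put the $k$-th and $k'$-th pieces at distance $2^{-\min(k,k')}$, and add the limit point. A ball of radius $\rho$ either lies in one piece or meets only pieces with $2^{-k}\le\rho$. In the second case, all but three of these pieces lie in a single ball of radius $\rho/2$. So the resulting compact space is doubling.
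\end{proof}

\subsection{Extension to half-snowflakes}\label{sec:snow}

We now take $G$ to be the $T$-dimensional hypercube. The doubling constant of $X$ then grows with $T$, but its half-snowflake constant does not.

\begin{lemma}\label{lem:snow}
If $G$ is a hypercube, then $X(G,k)$ is a $K$-half-snowflake for a universal constant $K$.
\end{lemma}

\begin{proof}
Realize $Y$ as the $1$-skeleton of $[0,1]^T$. We first show that
\begin{equation}\label{eq:cube}
\|y-y'\|_2^2\approx\min\big(d(y,y'),\,d(y,y')^2\big)\qquad(y,y'\in Y).
\end{equation}
The upper bound follows from $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$. If $y$ and $y'$ lie on edges that meet, then $\|y-y'\|_2\ge d(y,y')/\sqrt2$. If they lie on disjoint edges, then they differ by exactly $1$ in at least $\max(1,d(y,y')-3)$ coordinates. This proves \eqref{eq:cube}.

Realize $Y_j$ in the same way in $[0,a_j]^T$. The Gaussian kernel is positive definite \cite{Schoenberg}. So for each $\rho>0$ there is a map $\Gamma_\rho$ from $\R^T$ to the unit sphere of a Hilbert space with
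$$\|\Gamma_\rho(y)-\Gamma_\rho(y')\|^2=2\big(1-e^{-\|y-y'\|_2^2/\rho^2}\big).$$
For $x=(v,y_1,\dots,y_k)\in X$, let $\Phi(x)$ be the orthogonal sum of the following vectors.
\begin{itemize}
\item A vector $\phi_0(v)$, where $\|\phi_0(v)-\phi_0(v')\|^2\approx|v-v'|$. Such a map exists because the circle embeds isometrically in $L_1$.
\item For each $j$, the vector $\phi_j(x)=a_j^{-1/2}y_j$.
\item For each $j$ and each power of two $\rho\le a_j$, the vector $\phi_{j,\rho}(x)=\sqrt\rho\,\chi_{j,\rho}(v)\,\Gamma_\rho(y_j)$. Here $\chi_{j,\rho}=1$ if $w_j\le48\rho$, and $\chi_{j,\rho}(v)=\min\big(1,(3-\beta_j(v)/\rho)_+\big)$ otherwise.
\end{itemize}
Fix distinct points $x,x'$ and put $\Delta=d(x,x')$. We show that $\|\Phi(x)-\Phi(x')\|^2\approx\Delta$.

\medskip
\noindent{\em Upper bound.} The map $\phi_0$ contributes $O(\Delta)$. By \eqref{eq:cube}, $\phi_j$ contributes $O(\min(\Delta^2/a_j,\,\Delta,\,ma_j))$. Since $ma_{j+1}\le a_j/2$, these terms sum to $O(\Delta)$.

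The map $\phi_{j,\rho}$ has norm at most $\sqrt\rho$ and Lipschitz constant $O(1/\sqrt\rho)$, so it contributes $O(\min(\rho,\Delta^2/\rho))$. For a fixed $\rho$, at most one level has $w_j\le48\rho$ and $\rho\le a_j$. By Lemma \ref{lem:sparse}, at most four further levels have $\phi_{j,\rho}(x)\ne0$, and the same holds at $x'$. These maps therefore contribute $O(\sum_\rho\min(\rho,\Delta^2/\rho))=O(\Delta)$ in total.

\medskip
\noindent{\em Lower bound.} If $|v-v'|=\Delta$, then $\phi_0$ suffices. Otherwise $d(y_j,y_j')=\Delta>|v-v'|$ for some $j$. If $\Delta\ge a_j$, then $\phi_j$ suffices by \eqref{eq:cube}. If $\Delta<a_j$, choose a power of two $\rho\le a_j$ with $\Delta\le\rho<2\Delta$. Either $w_j\le48\rho$, or Lemma \ref{lem:branch} gives $\beta_j(v),\beta_j(v')\le2\rho$. In both cases $\chi_{j,\rho}(v)=\chi_{j,\rho}(v')=1$. Since $\|y_j-y_j'\|_2\gtrsim\rho$ by \eqref{eq:cube}, the map $\phi_{j,\rho}$ contributes $\Omega(\Delta)$.
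\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:snow}]
Let $T=\lceil\log\log n\rceil$ and $k=\lfloor c\log n/T\rfloor$, where $c>0$ is a small constant. Observation \ref{obs:basic}(c) gives $\log|X|\lesssim kT$, so $|X|\le n$. The hypercube has $h=T/2$, and it satisfies \eqref{eq:poincare} with $P=T$ by the Poincar\'e inequality on the cube \cite{Enflo}. For large $n$ we have $T\le k$, so Theorem \ref{thm:transfer} gives
$$\cneg(X)\gtrsim\sqrt{kT}\approx\sqrt{\log n}.$$
By Lemma \ref{lem:snow}, $X$ is a $K$-half-snowflake.
\end{proof}

We finish with the consequence for Sparsest Cut. Given nonnegative capacities and demands on the pairs of an $n$-point set, the Goemans--Linial relaxation minimizes
$$\frac{\sum\mathrm{cap}(x,y)\,\psi(x,y)}{\sum\mathrm{dem}(x,y)\,\psi(x,y)}$$
over pseudometrics $\psi$ of negative type. The {\em $K$-weak relaxation} minimizes the same ratio over squared Euclidean distances $\psi$ that satisfy only
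$$\psi(x_0,x_q)\le K\sum_{i=1}^q\psi(x_{i-1},x_i)\qquad\text{for all sequences }x_0,\dots,x_q .$$

\begin{corollary}
For every sufficiently large constant $K$, the largest ratio between the value of the Goemans--Linial relaxation and the value of the $K$-weak relaxation, over instances of size at most $n$, is $\Theta_K(\sqrt{\log n})$.
\end{corollary}

\begin{proof}
A weakly feasible $\psi$ is within a factor $K$ of its shortest-path pseudometric, which is therefore a $K$-half-snowflake. By \cite{CNR}, that pseudometric is within a factor $O_K(\sqrt{\log n})$ of a Euclidean one, and Euclidean pseudometrics have negative type. This gives the upper bound.

For the lower bound, take $X$ from Theorem \ref{thm:snow} and put $D=\cneg(X)/2$. The closed convex cone of pseudometrics of negative type on $X$ is disjoint from the box $\{\psi:d/D\le\psi\le d\}$. So some linear functional is nonnegative on the cone and negative on the box. Use its positive coefficients as capacities and the absolute values of its negative coefficients as demands. Then the Goemans--Linial value is at least $1$, while
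$$\sum\mathrm{cap}(x,y)\,d(x,y)<\frac1D\sum\mathrm{dem}(x,y)\,d(x,y).$$
The half-snowflake embedding of $X$ is weakly feasible, and its value is at most $K/D$.
\end{proof}

\end{document}
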